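\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fo}{F_\bullet}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cInd}{\mathrm{cInd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\tG}{\tilde G}
\newcommand{\tK}{\tilde K}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\tp}{\tilde\pi}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\fW}{\mathfrak W}

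\begin{document}

\title[Endoscopic classification by lowest types]{Endoscopic classification by lowest types for unramified unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a unitary group attached to an unramified quadratic extension of $p$-adic fields. We describe the endoscopic classification of the whole discrete series of $G$ by restriction to parahoric subgroups. To a family of pairs of partitions we attach an irreducible representation of a parahoric subgroup, the Shintani descent of a type for $\GL_n$. It occurs in exactly one member of a specified L-packet, and the character of the component group that labels this member is given by a closed formula in Artin conductors. Every discrete series representation is singled out in this way. The staircase partitions yield all supercuspidal representations of $G$ by compact induction. No tameness or regularity is assumed, and $p=2$ is allowed.
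\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Endoscopy labels the tempered representations of a $p$-adic unitary group by Galois data. The theory of types describes them by their restrictions to compact open subgroups. Tam \cite{Tam} connected the two descriptions for unramified unitary groups, when $p$ is odd and the parameter is very cuspidal. In this paper we connect them for all discrete series and all $p$. We find both the packet of a representation and its position in the packet.

We begin with the classification, then state the results, outline the proofs, and compare with earlier work.

\subsection{Endoscopic classification}

Let $F/\Fo$ be the unramified quadratic extension of a finite extension $\Fo$ of $\mathbb Q_p$, and let $\mu$ be the unramified quadratic character of $F^\times$. For a hermitian space $(V,h)$ put $\disc V=\mu(\det h)$. This sign distinguishes the two hermitian spaces $V^+$ and $V^-$ of dimension $n$.

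A \emph{parameter} is a bounded $n$-dimensional representation $\phi$ of $\mathcal W_F\times\mathrm{SU}_2$ that is conjugate-self-dual of sign $(-1)^{n-1}$. By \cite{Mok} and \cite{KMSW}, the irreducible tempered representations of $\U(V^+)$ and $\U(V^-)$ are partitioned into packets $\Pi_\phi=\Pi_\phi(V^+)\sqcup\Pi_\phi(V^-)$. There is a bijection $\pi\mapsto\langle\cdot,\pi\rangle$ from $\Pi_\phi$ to the characters of $\pi_0(S_\phi)$, where $S_\phi$ is the centralizer of the parameter. We normalize it by the Whittaker datum of Section \ref{s-not}. We write $\tp_\phi$ for the representation of $\GL_n(F)$ with Langlands parameter $\phi$.

A parameter has \emph{good parity} if each irreducible summand is itself conjugate-self-dual of sign $(-1)^{n-1}$. A character of $\pi_0(S_\phi)$ is then a sign $\varepsilon(\phi_j)$ for each isomorphism class of summands $\phi_j$, and we write $\pi(\phi,\varepsilon)$ for the corresponding representation. The discrete series is the case without repeated summands. All irreducible representations are obtained from those of good parity by irreducible parabolic induction and the Langlands classification.

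Let $\cC$ contain one conjugate-self-dual supercuspidal representation $\rho$ of $\GL_{d_\rho}(F)$ from each inertial class that has one, with $d_\rho$ arbitrary. The conjugate-self-dual members of the class are $\rho$ and $\rho\mu$, and their parameters have opposite signs \cite[\S3]{GGP}. So for each $a\ge1$, exactly one of the generalized Steinberg representations $\St_a(\rho)$, $\St_a(\rho\mu)$ has a parameter of sign $(-1)^{n-1}$. Call this parameter $\phi(\rho,a)$.

Suppose that $\tp_\phi$ is induced from representations $\St_{a_{\rho,i}}(\rho\chi_{\rho,i})$ with $\rho\in\cC$ and $\chi_{\rho,i}$ unramified. Then $\phi$ determines a partition $a_\rho$ for each $\rho$, and a parameter of good parity is determined by its partitions. For two such parameters, write $\phi'\le\phi$ if for all $\rho$ the partition $a'_\rho$ has the same size as $a_\rho$ and is dominated by it.

\subsection{Lowest types}

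A \emph{datum} $\nu$ assigns to each $\rho\in\cC$ a pair of partitions $\nu_\rho=(\nu^+_\rho,\nu^-_\rho)$, with $\sum_\rho d_\rho(|\nu_\rho^+|+|\nu_\rho^-|)=n$. It is \emph{cuspidal} if all these partitions are staircases $(m,m-1,\dots,1)$, $m\ge0$. Let $J$ be the set of pairs $j=(\rho,i)$ such that
\[
a_j=\nu_j^++\nu_j^->0,
\]
where $\nu_j^\pm$ is the $i$th part of $\nu^\pm_\rho$. Put $\phi_j=\phi(\rho,a_j)$, and define
\begin{equation}\label{e-label}
\phi_\nu=\bigoplus_{j\in J}\phi_j,\qquad
\varepsilon_\nu(\phi_j)=(-1)^{\nu_j^-+\sum_{k\ne j}f(\phi_j\otimes\phi_k^\vee)} .
\end{equation}
Here $f$ is the Artin conductor of a Weil--Deligne representation. It reduces to conductors of pairs of supercuspidal representations, which are computed from simple characters in \cite{BHK}.

In Sections \ref{s-rep} and \ref{s-hecke} we attach to $\nu$ a hermitian space $V_\nu$, a parahoric subgroup $\tK_\nu$ of $\GL(V_\nu)$, and an irreducible representation $\tl_\nu$ of $\tK_\nu$. The construction uses only the Bushnell--Kutzko types of the $\rho$ and the characters of symmetric groups. The pair $(\tK_\nu,\tl_\nu)$ is stable under the involution $\sigma$ that defines $\U(V_\nu)$. Let $K_\nu=\tK_\nu\cap\U(V_\nu)$. For a suitable extension of $\tl_\nu$ to $\tK_\nu\rtimes\langle\sigma\rangle$, the formula
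\[
\tr\lambda_\nu(\gamma)=\tr\tl_\nu(u\sigma),\qquad \gamma=u\,\sigma(u)\in K_\nu,\quad u\in\tK_\nu,
\]
defines an irreducible representation $\lambda_\nu$ of $K_\nu$. We call it the \emph{descent} of $\tl_\nu$.

\begin{thm}\label{t-main}
Let $p$ be any prime.
\begin{enumerate}[(i)]
\item The representation $\lambda_\nu$ occurs exactly once in $\pi(\phi_\nu,\varepsilon_\nu)$, and in no other member of $\Pi_{\phi_\nu}$. If it occurs in a member of $\Pi_\phi$, then $\phi\le\phi_\nu$.
\item Every pair $(\phi,\varepsilon)$ with $\phi$ of good parity equals $(\phi_\nu,\varepsilon_\nu)$ for some $\nu$.
\item If $\nu$ is cuspidal, then
\[
\cInd_{K_\nu}^{\U(V_\nu)}\lambda_\nu\cong\pi(\phi_\nu,\varepsilon_\nu).
\]
This gives a bijection from the cuspidal data to the irreducible supercuspidal representations of $\U(V^+)$ and $\U(V^-)$.
\end{enumerate}
\end{thm}

Parts (i) and (ii) compute the local Langlands correspondence. Given a tempered $\pi$ of good parity, choose $\nu$ with $\phi_\nu$ minimal such that $\lambda_\nu$ occurs in $\pi$. Then $\pi=\pi(\phi_\nu,\varepsilon_\nu)$. In this sense $\lambda_\nu$ is a lowest type of $\pi$.

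The proof rests on a formula for all multiplicities in all tempered representations. Write $[\lambda:\pi]$ for the dimension of the space of homomorphisms from $\lambda$ to $\pi$. Write $[\tl:\tp]_\sigma$ for the trace of $\sigma$ on the space of homomorphisms from $\tl$ to $\tp$, with the actions of $\sigma$ fixed in Section \ref{s-groups}. If $s\in S_\phi$ satisfies $s^2=1$ and has eigenspaces $\phi_+$ and $\phi_-$, put $\phi_s=\phi_+\oplus\mu\phi_-$.

\begin{thm}\label{t-mult}
Let $V=V^\pm$, let $\fa\subset\End(V)$ be an order stable under the adjoint, and let $\lambda$ be any irreducible representation of $\fa^\times\cap\U(V)$. Then $\lambda$ is the descent of a unique $\sigma$-stable irreducible representation $\tl$ of $\fa^\times$. For every parameter $\phi$ and every $s$ as above,
\[
\sum_{\pi\in\Pi_\phi(V)}\langle s,\pi\rangle\,[\lambda:\pi]=e(V)\,[\tl:\tp_{\phi_s}]_\sigma ,
\]
where $e(V)$ is the Kottwitz sign of $\U(V)$.
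\end{thm}

\subsection{Methodology}

The usual way to find the packet of a supercuspidal representation is to compute reducibility points in larger unitary groups. It needs a theory of types for those groups, and reducibility points do not separate the members of a packet. We work on $\GL_n(F)$ instead.

Since $F/\Fo$ is unramified, a compact element $\gamma$ of $\U(V)$ equals $u\,\sigma(u)$ for a unit $u$ of the order generated by $\gamma$. This matches conjugacy classes with twisted conjugacy classes in all parahoric subgroups at once (Section \ref{s-groups}). It also matches the ordinary and the twisted transfer factors, which gives Theorem \ref{t-mult} (Section \ref{s-endo}).

The type $\tl_\nu$ occurs once in each $\tp_{\phi_s}$ for $\phi=\phi_\nu$ (Sections \ref{s-rep} and \ref{s-hecke}), so the right side of Theorem \ref{t-mult} is a sign. The representations $\tp_{\phi_s}$ lie in one family of induced representations. We show that the normalized intertwining operator is constant on $\tl_\nu$ along this family. The sign can then be read from Shahidi's local coefficient, which accounts for the conductors in \eqref{e-label} (Section \ref{s-signs}).

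\subsection{Remarks on the literature}

\begin{enumerate}[(i)]
\item For odd $p$, Stevens \cite{Ste} constructed all supercuspidal representations of classical groups. Their parameters have been studied through reducibility points in \cite{Tam}, in \cite{BHS} for symplectic groups (up to unramified twists), and in \cite{BT} for some representations of ramified unitary groups. Oi \cite{Oi26} identified the correspondences of Arthur and Kaletha on toral supercuspidal representations. Cotner and Feng \cite{CF} study the parameters of Yu's supercuspidal representations. For $p=2$, Fintzen and Schwein \cite{FS} construct tame supercuspidal representations. To our knowledge, earlier work gives the label $\varepsilon$ neither for wild types nor for general non-cuspidal discrete series, and does not give the list in Theorem \ref{t-main}(iii) for $p=2$.

\item For Tam's parameters $\bigoplus_{i\in I}\phi_i$ of level $d$, a datum amounts to a partition $I=I_{\mathrm o}\sqcup I_{\mathrm e}$, with $\nu_i^-=1$ exactly for $i\in I_{\mathrm e}$. Those with $V_\nu=V^+$ are the ones with $\#I_{\mathrm e}$ even, which form his index set. Each $n_i=\dim\phi_i$ is odd and $f(\phi_i\otimes\phi_k^\vee)=n_in_k(d+1)$ for $i\ne k$. So \eqref{e-label} becomes $\varepsilon(\phi_i)=(-1)^{\nu_i^-+(n-1)(d+1)}$.

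\item The idea that base change should act on types by Shintani lifting is developed for $n\le3$ by Adler and Lansky \cite{AL} and by Blasco \cite{Bla}. The matching $\gamma\leftrightarrow u\sigma$ is the quadratic case of a construction of Kottwitz \cite{Kot}. The representations $\tl_\nu$ are modelled on the types of Schneider and Zink \cite{SZ}, and Theorem \ref{t-main} is analogous to Vogan's classification by lowest $K$-types for real groups.

\item We use the theorems of \cite{Mok} and \cite{KMSW} on tempered parameters as they are stated there, and so inherit their dependence on the stabilized twisted trace formula. The method does not apply to ramified $F/\Fo$. We define $\lambda_\nu$ by its character, and do not rewrite it in terms of the beta-extensions of \cite{Ste}.
\end{enumerate}

\section{Unitary groups}\label{s-groups}

\subsection{Notations}\label{s-not}

Let $\oo$, $\pp$, $\mathbf k$ and $q$ be the integers of $F$, their maximal ideal, the residue field and its cardinality. Let $\varpi$ be a uniformizer of $\Fo$, and denote Galois conjugation by a bar. Fix $\alpha\in\oo$ with $\alpha+\bar\alpha=1$. Fix an unramified additive character $\psi_\bullet$ of $\Fo$, and put $\psi=\psi_\bullet\circ\tr_{F/\Fo}$.

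Let $h_0$ be a hermitian form on $F^n$ whose Gram matrix is a unit times the antidiagonal matrix with entries $1,-1,1,\dots$. Let $\theta(g)$ be the inverse of the $h_0$-adjoint of $g$. The standard pinning and $\psi_\bullet$ give Whittaker data for $\U(h_0)=\U(V^+)$ and for $\GL_n(F)$. A $\theta$-stable irreducible generic representation is always extended to $\GL_n(F)\rtimes\langle\theta\rangle$ so that $\theta$ fixes its Whittaker functional.

Let $(V,h)$ be a hermitian space of dimension $n$, with adjoint $g\mapsto g^*$. Choose a basis, write $h(v,w)=h_0(v,bw)$, and put
\begin{equation}\label{e-sigma}
\sigma=b^{-1}\theta\in\GL_n(F)\theta .
\end{equation}
Then $\sigma^2=1$ and $\sigma(g)=(g^*)^{-1}$. A change of basis conjugates $\sigma$, so $\sigma$ acts canonically on each representation as above.

\subsection{The norm map}

Let $R$ be an $\oo$-algebra of finite cardinality, with an anti-involution $*$ that induces the bar on $\oo$. Put $\sigma(u)=(u^*)^{-1}$ and $\U(R)=(R^\times)^\sigma$.

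\begin{lem}\label{l-norm}
\begin{enumerate}[(i)]
\item Every unit $x=x^*$ equals $y^*y$ for a unit $y$. If $x\in1+I$ for a $*$-stable ideal $I$ in the radical, one can take $y\in1+I$.
\item For $\gamma\in\U(R)$ there is $u\in\oo[\gamma]^\times$ with $u\,\sigma(u)=\gamma$.
\item The relation $\delta^2=\gamma$ defines a bijection between the $R^\times$-conjugacy classes in the coset $R^\times\sigma$ and the conjugacy classes in $\U(R)$. Corresponding classes have centralizers of the same order.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo the radical, $R$ is a product of matrix algebras with an involution of the second kind and of pairs of matrix algebras exchanged by $*$. For such algebras, (i) is the uniqueness of hermitian forms over finite fields. It lifts by iterating the congruence $1+z\equiv(1+\alpha z)^*(1+\alpha z)$ modulo $z^2R$, valid for $z=z^*$.

For (ii) we may assume $R=\oo[\gamma]$, which is commutative. Hilbert's Theorem 90 reduces us to $\gamma\equiv1$ modulo the radical. Then $u=\bar\alpha+\alpha\gamma$ works, since $u^*=\gamma^{-1}u$.

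For (iii), take $\delta=u\sigma$ with $u$ as in (ii), and let $R_\gamma$ be the commutant of $\gamma$. An element that commutes with $\delta$ commutes with $\gamma$, hence with $u$ and $\sigma$. So $\delta$ and $\gamma$ have the same centralizer $\U(R_\gamma)$. Any other square root of $\gamma$ in $R^\times\sigma$ is $x\delta$ with $x=x^*\in R_\gamma^\times$, and it is conjugate to $\delta$ by (i). If $g\in R^\times$ conjugates $\gamma$ into $\U(R)$, then $g^*g\in R_\gamma^\times$, and (i) gives $g\in\U(R)R_\gamma^\times$. So $\gamma\mapsto\delta$ is well defined and injective on classes. It is surjective because on both sides the reciprocals of the centralizer orders add up to $1$.
\end{proof}

For a class function $\chi$ on $R^\times\sigma$, define $\Sh\,\chi$ on $\U(R)$ by $\Sh\,\chi(\delta^2)=\chi(\delta)$. By the lemma, $\Sh$ is a bijective isometry for the normalized inner products. It commutes with inflation and with restriction to $*$-stable subalgebras. By adjointness it commutes with induction.

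\subsection{Descent of characters}

\begin{prop}\label{p-descent}
Each $\sigma$-stable irreducible representation $\tl$ of $R^\times$ has a unique extension to $R^\times\rtimes\langle\sigma\rangle$ such that $\Sh(\tr\tl)$ is the character of an irreducible representation $\lambda$ of $\U(R)$. The map $\tl\mapsto\lambda$ is a bijection.
\end{prop}

We always use this extension. For $p$ odd and $R$ a matrix algebra over a finite field, the proposition is Kawanaka's theorem \cite{Kaw}. Like him we use Brauer's characterization of characters. The prime $p=2$ needs the next lemma. Its first part adapts the method of Halasi \cite{Hal} and Boyarchenko \cite{Boy} for algebra groups.

\begin{lem}\label{l-local}
Suppose that $R$ is local with residue field $\mathbf k$.
\begin{enumerate}[(i)]
\item Every $\sigma$-stable irreducible representation $\tl$ of $R^\times$ is induced from a $\sigma$-stable linear character of $R_1^\times$, for a $*$-stable subalgebra $R_1$.
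\item If $\chi$ is a $\sigma$-stable linear character of $R^\times$, then $u\,\sigma(u)\mapsto\chi(u)$ is a linear character of $\U(R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be the radical, so that $R^\times=\mathbf k^\times\times(1+A)$. For $c,y\in A$ and $u=1+(1+y)c$ we have
\begin{equation}\label{e-id}
1+yu=(1+y)(1+yc),\qquad u(1+yu)u^{-1}=(1+y)(1+cy).
\end{equation}

(i) Assume $\dim\tl>1$. Let $m\ge2$ be minimal such that $1+A^m$ acts by a character $\zeta$. For $x\in A$ and $y\in A^{m-1}$ put
\[
C(x,y)=\zeta([1+x,1+y]),\qquad D(x,y)=\zeta(1+xy)/\zeta(1+yx).
\]
The pairing $C$ is multiplicative in $1+x$ and in $1+y$. It is nontrivial by Schur's lemma. By \eqref{e-id}, $C((1+y)c,y)=D(c,y)$. Hence $D(A,A^m)=1$. Applying this twice gives $D(x_1x_2,y)=1$, and so $C(x_1x_2,y)=1$, for all $x_1,x_2\in A$. The elements $1+x_1x_2$ generate $1+A^2$. Therefore $C$ factors through $A/A^2\times A^{m-1}/A^m$, and $C=D$. In particular $C(ax,y)=C(x,ay)$ for $a\in\oo$.

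The $*$-fixed elements span $A^{m-1}$ over $\oo$, so we can choose $y=y^*$ with $C(\cdot,y)\ne1$. The group $N=1+\oo y+A^m$ is normal and $\sigma$-stable, and it acts through an abelian quotient. Its characters in $\tl$ form a torsor under $A/A_1$, where $A_1=\{x:C(x,\oo y)=1\}$ is a $*$-stable ideal, properly contained in $A$ and containing $A^2+\pp\cdot1$. The involution $\sigma$ acts semilinearly on the $\mathbf k$-vector space $A/A_1$, so $H^1(\langle\sigma\rangle,A/A_1)=0$. Thus one of these characters is fixed by $\sigma$. By Clifford theory, $\tl$ is induced from a $\sigma$-stable irreducible representation of $(\oo+A_1)^\times$. Conclude by induction on $\#R$.

(ii) It suffices to treat $\gamma\in\U(R)\cap(1+A)$. Put $u_\gamma=\bar\alpha+\alpha\gamma$ and $c_\gamma=(\gamma-1)u_\gamma^{-1}$. Then $c_\gamma^*=-c_\gamma$, $u_\gamma^{-1}=1-\alpha c_\gamma$ and $\gamma u_\gamma^{-1}=1+\bar\alpha c_\gamma$. It follows that
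\[
u_\gamma^{-1}u_{\gamma\gamma'}u_{\gamma'}^{-1}=1+\alpha\bar\alpha\,c_\gamma c_{\gamma'} .
\]
So we must show $\chi(1+cc')=1$ for skew elements $c,c'\in A$. The map $e\mapsto e+\alpha\bar\alpha\,ece$ is injective on the skew elements of the nilpotent algebra $A$, hence bijective. Choose $e$ with image $c'$, and put $b=\alpha e$. Then $1+cc'=(1+cb)(1+bc)^*$. Finally $\chi((1+bc)^*)=\chi(1+bc)^{-1}$, and $\chi(1+bc)=\chi(1+cb)$ by \eqref{e-id}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-descent}]
Let $\chi$ be the character of a representation of $R^\times\rtimes\langle\sigma\rangle$. We claim that the coefficients of $\Sh\,\chi$ in the irreducible characters of $\U(R)$ are algebraic integers.

By Brauer's theorem, integrality at a prime $\ell$ can be checked on subgroups $\langle c\rangle\times S$, with $c$ of order prime to $\ell$ and $S$ an $\ell$-group. So it suffices to show, for all such $c$ and $S$, that $g\mapsto\Sh\,\chi(cg)$ has integral coefficients on $S$. Let $\delta_c\in\oo[c]^\times\sigma$ be a square root of $c$. It acts on $\oo[S]^\times$ as $\sigma$ does. If $v\in\oo[S]^\times$ and $v\,\sigma(v)=g$, then $\Sh\,\chi(cg)=\chi(v\delta_c)$. On each eigenspace of $c$, the operator $\delta_c$ is a root of unity times an involution. We may therefore assume $c=1$ and $R=\oo[S]$. There are three cases.
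\begin{itemize}
\item If $\ell$ is odd, then $\Sh\,\chi(g)=\chi(g^{1/2}\sigma)$ with $g^{1/2}\in S$. Since $\sigma$ centralizes $S$, this is a virtual character of $S$.
\item If $\ell=p=2$, then $R$ is local with residue field $\mathbf k$. By Lemma \ref{l-local} and compatibility with induction, $\Sh\,\chi$ is a virtual character.
\item If $\ell=2\ne p$, then the square roots of elements of $S$ are $p$-regular. Let $A$ be the radical. Irreducible Brauer characters in characteristic $p$ are trivial on $1+A$, and the decomposition map is surjective. So on $p$-regular elements, $\chi$ agrees with a virtual character of $(R/A)^\times\rtimes\langle\sigma\rangle$. For a simple factor of $R/A$ stable under $*$, apply Kawanaka's theorem. For two exchanged factors, $R^\times$ is $\Gamma\times\Gamma$, and $\lambda\boxtimes\lambda$ descends to $\lambda$.
\end{itemize}
This proves the claim.

Now let $\chi$ extend $\tr\tl$. The squared absolute values of the coefficients of $\Sh\,\chi$ add up to $1$, and the same holds for all their Galois conjugates. A nonzero algebraic integer has a conjugate of absolute value at least $1$. So exactly one coefficient is nonzero, and it has absolute value $1$. It is $\pm1$ because $\Sh\,\chi(1)=\chi(\sigma)$ is an integer. The two extensions of $\tl$ give opposite signs. Bijectivity holds because the characters of the chosen extensions form an orthonormal basis of the class functions on $R^\times\sigma$.
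\end{proof}

\subsection{Orders and lattice functions}\label{s-orders}

Let $\fa\subset\End(V)$ be a $*$-stable $\oo$-order. By Lemma \ref{l-norm}(i), $\U(\fa)$ surjects onto $\U(\fa/I)$ for each open $*$-stable ideal $I$ in the radical. Passing to the limit, the preceding results hold for smooth representations of $\fa^\times$ and $\U(\fa)$. The bijection between conjugacy classes respects the measures that come from the normalized Haar measures. So $\Sh$ preserves the integral of any integrable class function.

A \emph{lattice function} on $V$ is a decreasing, left continuous map $\Lambda$ from $\mathbb R$ to lattices in $V$, with $\Lambda(r+1)=\pp\Lambda(r)$. Its \emph{jumps} are the classes $r\in\mathbb R/\mathbb Z$, with multiplicities $\dim_{\mathbf k}\Lambda(r)/\Lambda(r+)$. They determine $\Lambda$ up to $\GL(V)$. Let $\fa(\Lambda)$ be the hereditary order that preserves $\Lambda$. The dual of $\Lambda$ is $r\mapsto\{v:h(v,\Lambda((-r)+))\subset\pp\}$. If $\Lambda$ is self-dual, then $\fa(\Lambda)$ is $*$-stable and $\U(\fa(\Lambda))$ is a parahoric subgroup.

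A line of discriminant $1$, a line of discriminant $-1$, and a hyperbolic plane carry self-dual lattice functions with jumps $0$, $\frac12$, and any pair $\pm r$, respectively. By taking orthogonal sums, every symmetric multiset of jumps arises from a self-dual lattice function. The discriminant of the space is $-1$ raised to the multiplicity of $\frac12$.

\section{Representations}\label{s-rep}

\subsection{Maximal types}

Let $\rho\in\cC$, and let $t$ be the number of unramified characters that fix $\rho$. Since $\rho\mu\not\cong\rho$, the number $t$ is odd. Put $e=e_\rho=d_\rho/t$.

Consider the two sets of jumps $\frac1e\mathbb Z$ and $\frac1e(\mathbb Z+\frac12)$, with all multiplicities equal to $t$. Exactly one of them contains $\frac12$. So they give hermitian spaces $W_\rho^+$ and $W_\rho^-$ of dimension $d_\rho$, named so that $\disc W_\rho^\pm=\pm1$, with self-dual lattice functions $\Lambda_\rho^\pm$. We identify the two vector spaces so that $\Lambda_\rho^-(r)=\Lambda^+_\rho(r-\frac1{2e})$. Both lattice functions then have the same order $\mathfrak A$, which is principal of period $e$.

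By \cite[\S6.2, 8.4.1]{BK}, $\rho$ contains a maximal simple type attached to $\mathfrak A$, unique up to conjugation by $\mathfrak A^\times$. Let $\tl_\rho$ be the representation of $\mathfrak A^\times$ induced from it. It is irreducible, it is stable under the normalizer $\mathfrak K$ of $\mathfrak A$, and it occurs once in $\rho$. The irreducible representations containing it are the unramified twists of $\rho$. By uniqueness, it is $\sigma$-stable for both hermitian structures.

Now fix a datum $\nu$, and put
\[
V=V_\nu=\mathop{\perp}_\rho V_\rho,\qquad V_\rho=(W_\rho^+)^{|\nu^+_\rho|}\perp(W^-_\rho)^{|\nu_\rho^-|}.
\]
Number the summands $W_1,\dots,W_N$, and let $\rho_k$ be the element of $\cC$ belonging to $W_k$. Put $\tG=\GL(V)$, $M_0=\prod\GL(W_k)$ and $\tl_0=\boxtimes\tl_{\rho_k}$. For $y\in\mathbb R^N$ put
\[
\Lambda_y(r)=\bigoplus_k\Lambda^+_{\rho_k}(r-y_k/e_{\rho_k}),\qquad \tK_y=\fa(\Lambda_y)^\times .
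\]
For a subgroup $H$ of $\tG$ write $H_y=H\cap\tK_y$. Let $x_k$ be $0$ or $\frac12$ according as $\disc W_k$ is $1$ or $-1$. The dual of $\Lambda_y$ is $\Lambda_{2x-y}$. Put $\tK=\tK_\nu=\tK_x$ and $K=K_\nu=\tK^\sigma$.

\subsection{Parahoric induction}

All Levi subgroups below contain $M_0$. Let $P=HU$ and $\bar P=H\bar U$ be opposite parabolic subgroups. Shift $\Lambda_y$ on the blocks of $H$ by small distinct amounts, ordered according to $P$. This gives a point $z$ with
\[
H_z=H_y,\qquad U_z=U_y,\qquad \tK_z=U_zH_z\bar U_z\subset\tK_y .
\]
We call $z$ a \emph{$P$-perturbation} of $y$.

For a finite-dimensional representation $\xi$ of $H_y$, let $I_{H,y}(\xi)$ be the image of
\[
T:\Ind_{P_y}^{\tK_y}\xi\to\Ind_{\bar P_y}^{\tK_y}\xi,\qquad (Tf)(k)=\int_{\bar U_y}f(\bar uk)\,d\bar u,
\]
where $\bar U_y$ has volume $1$. This functor and the next lemma come from Dat \cite[\S2]{Dat} and from Crisp, Meir and Onn \cite{CMO}. The same definitions apply with a Levi subgroup in place of $\tG$. Write $e_U$ for the average over $U_y$.

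\begin{lem}\label{l-par}
\begin{enumerate}[(i)]
\item $\Hom_{\tK_y}(I_{H,y}(\xi),\Pi)\cong\Hom_{H_y}(\xi,e_Ue_{\bar U}\Pi)$ for smooth $\Pi$.
\item Up to isomorphism, $I_{H,y}$ is transitive in $H$ and independent of $P$.
\item Suppose that $\tK_y=U_yH_y\bar U_y$ and that $\xi$ is irreducible. Then $I_{H,y}(\xi)$ is irreducible, and it is the only common constituent of the source and target of $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Under Frobenius reciprocity, composition with $T$ becomes the map $e_U:\Pi^{\bar U_y}\to\Pi^{U_y}$. This gives (i). Transitivity follows because $H_y$ commutes with $e_U$ and $e_{\bar U}$. The operator for $\bar P$ is the adjoint of $T$, so $P$ and $\bar P$ give isomorphic representations. By transitivity so do any two adjacent parabolic subgroups, which proves (ii). In (iii), Mackey's formula shows that the homomorphisms from source to target form a line. The operator $T$ is nonzero, since $f(um\bar u)=\xi(m)v$ gives $Tf(1)=v$.
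\end{proof}

We use the following theorem of Dat, which holds for all $p$.

\begin{thm}[{\cite[\S\S3, 7]{Dat}}]\label{t-dat}
Let $H$ be a Levi subgroup, $M_0U$ a parabolic subgroup of $H$, and $\Pi$ a smooth representation of $H$. For every $y$, the projection $e_Ue_{\bar U}\Pi\to\Pi_U$ to the Jacquet module is bijective on the $\tl_0$-isotypic parts.
\end{thm}

In Dat's terminology, the idempotent attached to a product of simple characters of $M_0$ is good for $M_0U$. This gives the statement for the isotypic parts of that product, and $\tl_0$ contains such a product. The statement at $y$ follows from the statement at an $M_0\bar U$-perturbation of $y$, so only generic $y$ matter.

Let $\Xi_y^H$ be the representation of $H_y$ obtained from $\tl_0$ by parahoric induction, and put $\Xi_y=\Xi_y^{\tG}$. Call an irreducible representation of $H_y$ \emph{standard} if it occurs in $\Xi^H_y$.

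\begin{prop}\label{p-jacq}
Let $P=HU$, and let $\xi$ be a standard representation of $H_y$.
\begin{enumerate}[(i)]
\item Each irreducible representation of $H$ that contains $\xi$ has inertial support $(M_0,\boxtimes\rho_k)$.
\item $\Hom_{\tK_y}(I_{H,y}(\xi),\Pi)\cong\Hom_{H_y}(\xi,\Pi_U)$ for smooth representations $\Pi$ of $\tG$.
\item If $z$ is a $P$-perturbation of $y$, then $I_{H,y}(\xi)\cong\Ind_{\tK_z}^{\tK_y}I_{H,z}(\xi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{l-par}(i) and Theorem \ref{t-dat}. By the same results for $\tG$ and for $H$, and by transitivity, the map $e_Ue_{\bar U}\Pi\to\Pi_U$ becomes bijective after applying $\Hom_{H_y}(\Xi^H_y,-)$. This gives (ii).

In (iii), the operator $T$ for $y$ factors through the one induced from $z$. So the left side is a quotient of the right side. By (ii), both have the same multiplicity in every irreducible representation of $\tG$. Every irreducible representation of $\tK_y$ occurs in one of these, so the two sides are isomorphic.
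\end{proof}

\section{Hecke algebras}\label{s-hecke}

\subsection{One inertial class}\label{s-one}

Suppose that $\nu$ is supported on a single $\rho$, and put $N^\pm=|\nu^\pm|$. Then $x=(0,\dots,0,\frac12,\dots,\frac12)$. The group
\[
\fW=(\mathfrak K\wr S_N)/(\mathfrak A^\times)^N=\mathbb Z^N\rtimes S_N
\]
acts on $\mathbb R^N$ in the usual way. The stabilizer of $x$ is $\fW_x=S_{N^+}\times S_{N^-}$. Take $y$ in the alcove $y_1<\dots<y_N<y_1+1$, whose closure contains $0$ and $x$.

The order $\fa(\Lambda_y)$ is principal of period $Ne$. It carries a simple type for the inertial class of $\rho^{\boxtimes N}$, which induces irreducibly to $\tK_y$. The simple type is induced from a cover of the product of the maximal simple types \cite[7.2.17, 7.3.2]{BK}. A cover injects into Jacquet modules. So the induced representation of $\tK_y$ contains $\tl_0$ both in its $U_y$-invariants and in its $\bar U_y$-invariants, for a parabolic subgroup $M_0U$. By Lemma \ref{l-par}(iii), it equals $\Xi_y$.

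We can therefore quote the following from \cite[5.6.6, \S\S7.6--7.7]{BK}.
\begin{itemize}
\item The Hecke algebra $\cH$ of $\Xi_y$ has a basis $T_w$, $w\in\fW$, with $T_w$ supported on $\tK_yw\tK_y$. It is the Iwahori--Hecke algebra of $\fW$ with parameter $q^t$.
\item Let $\Pi$ be parabolically induced from $\boxtimes_i\St_{b_i}(\rho\chi_i)$, with $\chi_i$ unramified. Then the $\cH$-module of $\Pi$, restricted to the subalgebra of $S_N$, is induced from the sign character of the subalgebra of $S_b=\prod S_{b_i}$.
\end{itemize}

Let $z$ be in the closure of the alcove. By Proposition \ref{p-jacq}(iii), $\Xi_z$ is induced from $\Xi_y$. Its commuting algebra is thus the span $\cH_z$ of the $T_w$ with $w\in\fW_z$. By Tits deformation, the standard representations of $\tK_z$ correspond to the irreducible characters of $\fW_z$, compatibly with induction. We define $\tl_\nu$ to be the standard representation of $\tK$ that corresponds to
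\[
(\chi^{\nu^+}\boxtimes\chi^{\nu^-})\otimes\sgn .
\]
Here $\chi^{\nu^\pm}$ are the characters of the symmetric groups, with $\chi^{(m)}$ trivial.

Let $w_0\in K$ be the block permutation matrix of the longest element of $\fW_x$, and put $\sigma'=w_0\sigma$. This involution acts on $\mathbb R^N$ by $y\mapsto x-w_0(y-x)$, which preserves the alcove. It also preserves $M_0$ and $\tl_0$, and hence $\Xi_y$. So it acts on $\cH$, and sends $T_w$ to a multiple of $T_{\sigma'(w)}$. For a simple reflection, the quadratic relation forces the multiple to be $1$. On $\cH_x$ the action is therefore conjugation by $T_{w_0}$. In particular $\tl_\nu$ is $\sigma$-stable.

\subsection{The general case}

For any datum $\nu$, put
\[
L=\prod_\rho\GL(V_\rho),\qquad \xi_L=\boxtimes_\rho\tl_{\nu_\rho},\qquad \tl_\nu=I_{L,x}(\xi_L).
\]
Grouping consecutive summands gives a decomposition $V=\perp_{j\in J}V_j$, where
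\[
V_j=(W_\rho^+)^{\nu_j^+}\perp(W_\rho^-)^{\nu_j^-},\qquad \disc V_j=(-1)^{\nu_j^-},
\]
for $j=(\rho,i)$. Let $M=\prod_j\GL(V_j)\subset L$, and let $\tau_\nu=\boxtimes_j\tp_{\phi_j}$, a discrete series representation of $M$.

\begin{prop}\label{p-type}
\begin{enumerate}[(i)]
\item Let $\tau$ be a representation of $L$ of finite length whose constituents have inertial support $(M_0,\boxtimes\rho_k)$. Then $[\tl_\nu:\Ind\,\tau]=[\xi_L:\tau]$, where $\Ind$ is parabolic induction.
\item The representation $\tl_\nu$ is irreducible, standard and $\sigma$-stable.
\item Let $\Pi$ be parabolically induced from representations $\St_{b_{\rho,i}}(\rho\chi_{\rho,i})$, with $\chi_{\rho,i}$ unramified and $b_\rho$ a partition. Then $[\tl_\nu:\Pi]=0$ unless $b_\rho\le\nu_\rho^++\nu^-_\rho$ for all $\rho$. If equality holds for all $\rho$, then $[\tl_\nu:\Pi]=1$.
\item The representation $\tau_\nu$ contains a unique standard representation $\xi_M$ of $M_x$. It occurs once and is $\sigma$-stable, and $\tl_\nu$ occurs in $I_{M,x}(\xi_M)$.
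\end{enumerate}
\end{prop}

\begin{proof}
(i) The classes $\rho$ are distinct. So by the geometric lemma, $\tau$ is the only part of the Jacquet module of $\Ind\,\tau$ with the given inertial support. Apply Proposition \ref{p-jacq}(i) and (ii).

(ii) Choose an irreducible $\tau$ with $m=[\xi_L:\tau]>0$, and a parabolic subgroup $Q$ with Levi factor $L$. The functions in $\Ind_Q^{\tG}\tau$ supported on $Q\tK$ contain $m$ copies of $\tl_\nu$. Now (i) shows that $\tl_\nu\ne0$ and $m\dim\End(\tl_\nu)\le m$. So $\tl_\nu$ is irreducible. It is standard and $\sigma$-stable by Lemma \ref{l-par}(ii).

(iii) By (i) and Proposition \ref{p-jacq}(i), we may assume that there is one class $\rho$ and that $|b|=N$. The multiplicity is then that of $\chi^{\nu^+}\boxtimes\chi^{\nu^-}$ in the permutation module of $S_N/S_b$. This is the coefficient of the monomial $X^b$ in the product of Schur functions $s_{\nu^+}s_{\nu^-}$. Each $s_{\nu^\pm}$ is $X^{\nu^\pm}$ plus monomials that are lower in the dominance order, so (iii) follows.

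(iv) The Jacquet module of $\tau_\nu$ for $M_0$ is irreducible. So $[\Xi_x^M:\tau_\nu]=1$ by Theorem \ref{t-dat}. This gives $\xi_M$, which is $\sigma$-stable by uniqueness.

For the last assertion we may assume, by transitivity, that there is one class. There is a parabolic subgroup with Levi factor $M$ for which a perturbation $z$ of $x$ lies in the closure of the alcove. Then $\fW_z=S_{\nu^+}\times S_{\nu^-}$. The representation $I_{M,z}(\xi_M)$ is irreducible and standard. It occurs in $\St_N(\rho)$ by Proposition \ref{p-jacq}(ii), because the Jacquet module of $\St_N(\rho)$ for $M$ is an unramified twist of $\tau_\nu$. So it corresponds to the sign character of $\fW_z$. By Proposition \ref{p-jacq}(iii), $I_{M,x}(\xi_M)$ corresponds to $\Ind_{\fW_z}^{\fW_x}\sgn$. By Young's rule it contains $\tl_\nu$.
\end{proof}

We define $\lambda_\nu$ to be the descent of $\tl_\nu$ given by Proposition \ref{p-descent}.

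\subsection{Intertwining for staircases}

\begin{prop}\label{p-int}
If $\nu$ is cuspidal and supported on one class, then $\cInd_K^{\U(V)}\lambda_\nu$ is irreducible.
\end{prop}

\begin{proof}
By Mautner's criterion, it suffices to show that no $g\in\U(V)\smallsetminus K$ intertwines $\lambda_\nu$. Let $\fa=\fa(\Lambda_x)$, and apply the isometry $\Sh$ to the $*$-stable order $\fa\cap g\fa g^{-1}$. The dimension of the intertwining space of $\lambda_\nu$ at $g$ is then the trace of $\sigma$ on
\[
\Hom_{\tK\cap g\tK g^{-1}}(\tl_\nu,{}^g\tl_\nu)=\Hom_{\tK}(\tl_\nu,Y).
\]
Here $Y$ is the summand of $\cInd_{\tK}^{\tG}\tl_\nu$ that belongs to the double coset of $g$. Since $w_0\in\tK$, we may replace $\sigma$ by $\sigma'$.

Let $E$ be the $\cH_x$-module of $\tl_\nu$. The $\cH$-module of $\cInd\,\tl_\nu$ is $\cH\otimes_{\cH_x}E$. The part that comes from $Y$ is a sum of spaces $\cH_xT_w\cH_x\otimes_{\cH_x}E$, over certain nontrivial double cosets of $\fW_x$. Only the $\sigma'$-stable double cosets contribute to the trace. Let $w\ne1$ be the shortest element of one of them, so that $\sigma'(w)=w$.

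The group $\fW'=\fW_x\cap w\fW_xw^{-1}$ is a $\sigma'$-stable standard parabolic subgroup of $\fW_x$. Let $\cH'\subset\cH_x$ be its algebra. Our space is induced from the $\sigma'$-stable $\cH'$-module $T_w\otimes E$. By Frobenius reciprocity, it suffices to show that the character of $E$ vanishes on $\cH'\sigma'$. By Tits deformation for $\cH'\rtimes\langle\sigma'\rangle\subset\cH_x\rtimes\langle\sigma'\rangle$, this amounts to the vanishing of $\chi^{\nu^+}\boxtimes\chi^{\nu^-}$ on $\fW'w_0$.

The vector $wx-x$ is nonzero and is fixed by $\fW'$. The point $wx$ is fixed by $\sigma'$, so $w_0$ sends this vector to its negative. Hence $\fW'\ne\fW_x$. In one of the two symmetric groups, $\fW'$ is thus a Young subgroup with at least two blocks, and $w_0$ exchanges the first block with the last. So every element of $\fW'w_0$ has a cycle of even length. All hook lengths of a staircase are odd. By the Murnaghan--Nakayama rule, its character vanishes on such elements.
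\end{proof}

\section{Signs}\label{s-signs}

In this section we compute the trace of $\sigma$ on a type inside an induced representation. Let $V=V_1\perp\dots\perp V_r$ be a grouping of the summands $W_k$. Let $H=\prod\GL(V_j)$, and let $P=HU$ be the block upper triangular subgroup, so that $\sigma(P)=\bar P$. Let $\tau=\boxtimes\tau_j$ be an irreducible, tempered, $\sigma$-stable representation of $H$.

For an unramified character $\omega=\boxtimes(\omega_j\circ\det)$, let $\tp_\omega=\Ind_P^{\tG}(\tau\omega)$, with normalized induction. Let
\[
\mathcal J(\omega):\Ind_P^{\tG}(\tau\omega)\to\Ind_{\bar P}^{\tG}(\tau\omega)
\]
be the standard intertwining integral over $\bar U$, with $\bar U_x$ of volume $1$. Put $\zeta_j=\omega_j(\varpi)/\omega_{j+1}(\varpi)$. The integral converges when all $|\zeta_j|<1$, and its image is then the Langlands quotient. Let $f_{jk}=f_{kj}$ be the conductor of the pair $\tau_j\times\tau_k^\vee$.

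\begin{prop}\label{p-sign}
Let $\xi$ be a $\sigma$-stable irreducible representation of $H_x$, and let $\tl$ be a $\sigma$-stable irreducible constituent of $I_{H,x}(\xi)$. Assume that
\begin{enumerate}[(a)]
\item $[\tl:\tp_1]=[\xi:\tau]>0$;
\item $\tl$ does not occur in $\ker\mathcal J(\omega)$ when all $|\zeta_j|<1$.
\end{enumerate}
Then there is a constant $c\ne0$ such that, for all $\omega\in\{1,\mu\}^r$,
\[
[\tl:\tp_\omega]_\sigma=c\,[\xi:\tau]_\sigma\prod_{j:\,\omega_j=\mu}\Bigl(\disc V_j\cdot(-1)^{\sum_{k\ne j}f_{jk}}\Bigr).
\]
\end{prop}

\begin{proof}
Below, $c$ denotes various nonzero constants independent of $\omega$. For $j<k$ write $L_{jk}(s)$ and $\epsilon_{jk}(s)$ for the local factors of $\tau_j\omega_j\times(\tau_k\omega_k)^\vee$ with respect to $\psi$. Write $L_{jk}^\vee(s)$ for the $L$-factor of the contragredient pair.

\emph{Step 1: the multiplicity spaces.}
Put $X=\Hom_{H_x}(\xi,\tau)$. Choose an embedding $\iota:\tl\to\Ind_{P_x}^{\tK}\xi$ with $\bar\iota=T\iota\ne0$. The functions in $\tp_\omega$ supported on $P\tK$ contain $X\otimes\Ind_{P_x}^{\tK}\xi$. The restriction of $\tp_\omega$ to $\tK$ does not depend on $\omega$. So (a) shows that $\tl$ occurs once in $\Ind_{P_x}^{\tK}\xi$, and that
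\[
\Hom_{\tK}(\tl,\tp_\omega)=X\otimes\iota .
\]
The same holds for $\bar P$ and $\bar\iota$. Thus $\mathcal J(\omega)$ defines an endomorphism $j(\zeta)$ of $X$, which is rational in $\zeta$.

\emph{Step 2: $j(\zeta)$ is a power series with constant term $1$.}
Let $f$ be supported on $P\tK$ and let $k\in\tK$. The integral $\int f(\bar uk)\,d\bar u$ runs over the elements $\bar u=umk'$ with $u\in U$, $m\in H$ and $k'\in\tK$. The integrand depends on $\omega$ through the factor $\omega(m)=\prod\zeta_j^{h_j}$, where $h_j$ is the valuation of $\det m_1\cdots\det m_j$. This product is the $j$th leading block minor of $k'^{-1}=\bar u^{-1}um$. Hence $h_j\ge0$. If all $h_j$ vanish, Gaussian elimination inside $\fa(\Lambda_x)$ shows that $\bar u\in\bar U_x$. So the constant term is $T$, and $j(0)=1$.

\emph{Step 3: the normalized operator is constant.}
Put
\[
n(\zeta)=j(\zeta)\prod_{j<k}L_{jk}(1)/L_{jk}(0).
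\]
For unitary $\omega$, the operator $n(\zeta)$ is holomorphic, and it is a fixed positive multiple $\kappa$ of a unitary operator \cite[Theorem 7.9]{Sha90}. Fix such a $\zeta$, and consider $n(\beta\zeta)$ for $\beta\in\mathbb C$ with $|\beta|\le1$. Since $\tau$ is tempered, the $L$-factors have no zeros or poles for $|\beta|<1$, and they equal $1$ at $\beta=0$. By (b) and Step 2, $n(\beta\zeta)$ is holomorphic and invertible on the closed disc.

The maximum principle, applied to $n$ and to $n^{-1}$, gives $\|n(\beta\zeta)v\|=\kappa\|v\|$ for all $\beta$ and all $v\in X$. A holomorphic map into a Hilbert space with constant norm is constant. So $n(\zeta)=n(0)=1$.

\emph{Step 4: the action of $\sigma$.}
Choose a basis adapted to the $V_j$. Let $w$ be the permutation matrix that reverses the order of the blocks, so that $\theta(P)=w\bar Pw^{-1}$. The matrix $b$ of \eqref{e-sigma} is $wm$, with $m\in H$ and $\mu(\det m_j)=\disc V_j$. Fix an isomorphism $B$ from $\tau\circ\mathrm{Ad}(w^{-1})\circ\theta$ to $\tau$. The operator
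\[
(A_\omega f)(g)=B\,(\mathcal J(\omega)f)(w^{-1}\theta(g))
\]
intertwines $\tp_\omega$ with $\tp_{\omega^{-1}}\circ\theta$.

Equip each $\tp_\omega$ with the Whittaker functional given by the Jacquet integral, which is holomorphic in $\omega$ and never zero. Since $\theta$ preserves the Whittaker datum, composition with $\theta$ carries the Jacquet integral for $\theta(P)$ to that for $P$. Let $C(\omega)$ be Shahidi's local coefficient. By its definition, $c\,C(\omega)A_\omega$ preserves the Whittaker functionals. By \cite[Theorem 5.1]{Sha84} and multiplicativity,
\[
C(\omega)=c\prod_{j<k}\epsilon_{jk}(0)\,L^\vee_{jk}(1)/L_{jk}(0).
\]
In particular $C(\omega)A_\omega$ is holomorphic at unitary $\omega$.

Now let $\omega\in\{1,\mu\}^r$. Then $\tp_\omega$ is irreducible and $\tp_\omega(\theta)=c\,C(\omega)A_\omega$. Since $\theta(gb^{-1})=b\,\sigma(g)$, we get
\[
(\tp_\omega(\sigma)f)(g)=c\,\omega(m)\,\tau(\sigma)\,\bigl(C(\omega)\mathcal J(\omega)f\bigr)(\sigma(g)).
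\]
Each $\tau_j\omega_j$ is conjugate-self-dual, so $L_{jk}^\vee=L_{jk}$. By Step 3, $C(\omega)\mathcal J(\omega)$ acts on $X$ by the scalar
\[
c\prod_{j<k}\epsilon_{jk}(0)=c\prod_{j<k}\bigl(\omega_j(\varpi)/\omega_k(\varpi)\bigr)^{f_{jk}} .
\]
Transporting $\bar\iota$ by $\sigma$ gives an embedding of $\tl$ in $\Ind_{P_x}^{\tK}\xi$. By Step 1 it is a nonzero multiple of $\iota$. So $\sigma$ acts on $X\otimes\iota$ by its action on $X$, multiplied by $c\,\omega(m)$ and by the last scalar. Taking traces proves the proposition.
\end{proof}

\begin{cor}\label{c-sign}
\begin{enumerate}[(i)]
\item Let $\phi=\phi_\nu$. For $s\in\{\pm1\}^J\subset S_\phi$ we have $[\tl_\nu:\tp_{\phi_s}]_\sigma=\pm\varepsilon_\nu(s)$, with a sign independent of $s$.
\item Let $\tau=\boxtimes_\rho\tau_\rho$ be an irreducible, tempered, $\sigma$-stable representation of $L$ with inertial support $(M_0,\boxtimes\rho_k)$. If $[\tl_\nu:\Ind\,\tau]_\sigma\ne0$, then $[\tl_{\nu_\rho}:\tau_\rho]_\sigma\ne0$ for all $\rho$.
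\end{enumerate}
\end{cor}

\begin{proof}
(i) Apply the proposition to $M$, $\tau_\nu$ and $\xi_M$. Condition (a) holds by Proposition \ref{p-type}(iii) and (iv).

For (b), consider a constituent of $\tp_\omega$ other than the Langlands quotient. By \cite[Theorem 7.1]{Zel} and the Zelevinsky involution, it is the Langlands quotient for a multisegment obtained by replacing, one or more times, two linked segments by their union and intersection. Each replacement strictly raises one of the partitions in the dominance order. By Proposition \ref{p-type}(iii), the constituent does not contain $\tl_\nu$.

Now $\tp_{\phi_s}=\tp_\omega$, where $\omega_j=\mu$ exactly when $s_j=-1$, and the product in the proposition is $\varepsilon_\nu(s)$. The remaining constant is $\pm1$, since we are taking the trace of an involution on a line.

(ii) Apply the proposition to $L$, $\tau$ and $\xi_L$. Condition (a) is Proposition \ref{p-type}(i). Condition (b) holds because every $\tp_\omega$ is irreducible.
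\end{proof}

\section{Endoscopic classification}\label{s-endo}

\subsection{Character identities}

Let $\phi$ be a parameter, let $s\in S_\phi$ satisfy $s^2=1$, and put $n_\pm=\dim\phi_\pm$. The quasi-split group $G'=\U_{n_+}\times\U_{n_-}$ has the parameter $\phi'=(\mu^{n_-}\phi_+,\mu^{n_+}\phi_-)$. Let $S\Theta_{\phi'}$ be its stable character.

With the $L$-embedding defined by the characters $(\mu^{n_-},\mu^{n_+})$, the group $G'$ is endoscopic for $\U(V)$, and $\phi'$ maps to $\phi$. With the characters $(\mu^{n_-},\mu^{n_++1})$, it is a twisted endoscopic group for $\GL_n(F)\theta$, and $\phi'$ maps to $\phi_s$. By \cite[Theorem 3.2.1]{Mok}, \cite[Theorem 1.6.1]{KMSW} and the Weyl integration formula,
\begin{align}
e(V)\,D(\gamma)^{1/2}\sum_{\pi\in\Pi_\phi(V)}\langle s,\pi\rangle\Theta_\pi(\gamma)&=\sum_{\gamma'}\Delta(\gamma',\gamma)\,D(\gamma')^{1/2}S\Theta_{\phi'}(\gamma'),\label{e-ord}\\
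D(\delta)^{1/2}\,\Theta_{\tp_{\phi_s}}(\delta)&=\sum_{\gamma'}\tilde\Delta(\gamma',\delta)\,D(\gamma')^{1/2}S\Theta_{\phi'}(\gamma').\label{e-tw}
\end{align}
Here $\gamma\in\U(V)$ and $\delta\in\GL_n(F)\theta$ are regular, $D$ is the absolute value of the Weyl discriminant, and $\gamma'$ runs over the stable classes in $G'$ that match $\gamma$ or $\delta$. The transfer factors are taken without the term $\Delta_{IV}$, and their normalizations do not depend on $\phi$.

\subsection{Comparison of transfer factors}

Let $\gamma\in\U(V)$ be regular and compact, and assume that $-1$ is not an eigenvalue. Choose $u\in\oo[\gamma]^\times$ with $u\,\sigma(u)=\gamma$, and put $\delta=u\sigma$.

The sums in \eqref{e-ord} and \eqref{e-tw} then run over the same classes $\gamma'$. These correspond to the factorizations $Q=Q_+Q_-$ of the characteristic polynomial of $\gamma$ into conjugate-self-reciprocal factors of degrees $n_\pm$. Also $\mathrm{Ad}\,\delta$ is semilinear on $\End(V)/F[\gamma]$, so on that space $\det_{\Fo}(1-\mathrm{Ad}\,\delta)=\det_F(1-\mathrm{Ad}\,\gamma)$. Hence $D(\delta)/D(\gamma)$ is constant.

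\begin{lem}\label{l-transfer}
The ratio $\tilde\Delta(\gamma',\delta)/\Delta(\gamma',\gamma)$ depends only on $(n_+,n_-)$.
\end{lem}

\begin{proof}
Write $F[\gamma]=\prod F_i$, where each $F_i$ is either a $*$-stable field or a pair of fields exchanged by $*$. Let $\gamma_i$ be the component of $\gamma$ in $F_i$. Identify $V$ with $F[\gamma]$. Then $h$ is the trace form of an element $(c_i)$. The element $\delta$ corresponds to the sesquilinear form $h(v,u^{-1}w)$, which is the trace form of an element $(x_i)$. Each $x_i/c_i$ is a unit.

We use Waldspurger's formulas \cite[Proposition 1.10]{Wal}. If $F_i$ is a field, it is unramified over its $*$-fixed subfield, so the associated quadratic character is $(-1)^{v_i}$, where $v_i$ is the valuation. All the characters involved are unramified, so units may be dropped. The formulas then read
\begin{align*}
\Delta&=c\,\mu(Q_-(-1))^{n_+}\mu(Q_+(-1))^{n_-}\prod_i(-1)^{v_i\left(c_iQ'(\gamma_i)Q(-1)^{-1}(1+\gamma_i)^{n}\right)},\\
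\tilde\Delta&=\tilde c\,\mu(Q_-(-1))^{n_++1}\mu(Q_+(-1))^{n_-}\prod_i(-1)^{v_i\left(x_i^{-1}Q'(\gamma_i)Q(-1)^{-1}(1+\gamma_i)^{n+1}\right)}.
\end{align*}
The products run over the fields $F_i$ that belong to $Q_-$, and $c,\tilde c$ are constants. The constant $c$ is the same for $V^+$ and $V^-$. Indeed, by the definition of transfer factors on pure inner forms, replacing $(c_i)$ by any other family $(c_i')$ multiplies $\Delta$ by $\prod_i(-1)^{v_i(c_i'/c_i)}$.

The ratio is therefore a constant times $\mu(Q_-(-1))\prod_i(-1)^{v_i(1+\gamma_i)}$. Up to sign, $Q_-(-1)$ is the product of the norms of the $1+\gamma_i$. A $*$-stable field $F_i$ has odd residue degree over $F$, so it contributes $(-1)^{v_i(1+\gamma_i)}$ to $\mu(Q_-(-1))$. For an exchanged pair, $\gamma_i=(y,y^{-1})$ with $y$ a unit. Then $1+y$ and $1+y^{-1}$ have the same valuation, and the contribution is $1$. So the ratio is constant.
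\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mult}]
The first assertion is Proposition \ref{p-descent}, extended to orders in Section \ref{s-orders}. By Lemma \ref{l-transfer},
\[
\Theta_{\tp_{\phi_s}}(\delta)=c(n_+,n_-)\,e(V)\sum_{\pi\in\Pi_\phi(V)}\langle s,\pi\rangle\Theta_\pi(\gamma)
\]
for almost all $\gamma\in\U(\fa)$. Characters and twisted characters are locally integrable \cite{Clo}, and $\Sh$ preserves integrals. Multiply by the complex conjugate of $\tr\tl(\delta)=\tr\lambda(\gamma)$ and integrate. This gives the formula of the theorem up to the factor $c(n_+,n_-)$.

To find this factor, take $\phi=(\mu^{n-1})^{\oplus n}$, $h=h_0$, $\fa=M_n(\oo)$ and $\lambda$ trivial. The packet $\Pi_\phi(V^+)$ has one spherical member, and its character is trivial \cite[Theorem 2.5.1]{Mok}. The Whittaker functional of $\tp_{\phi_s}$ is nonzero on the spherical line by the Casselman--Shalika formula, so $\theta$ acts trivially on that line. Hence $c(n_+,n_-)=1$.
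\end{proof}

\subsection{Packets and labels}

\begin{proof}[Proof of Theorem \ref{t-main}(i)]
By Theorem \ref{t-mult} and Corollary \ref{c-sign}(i),
\[
\sum_{\pi\in\Pi_{\phi_\nu}(V_\nu)}\langle s,\pi\rangle[\lambda_\nu:\pi]=\pm\varepsilon_\nu(s)
\]
for all $s\in\{\pm1\}^J$. This group surjects onto $\pi_0(S_{\phi_\nu})$, and distinct members of the packet have distinct characters. The first assertion follows from the linear independence of characters.

Suppose that $\lambda_\nu$ occurs in a member of $\Pi_\phi$. For $s=1$, the left side of Theorem \ref{t-mult} is positive. So
\begin{equation}\label{e-nonzero}
[\tl_\nu:\tp_\phi]_\sigma\ne0 .
\end{equation}
In particular $\tl_\nu$ occurs in $\tp_\phi$. Propositions \ref{p-jacq}(i) and \ref{p-type}(iii) give $\phi\le\phi_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(ii)]
Fix $\rho$, and let $b_1<b_2<\cdots$ be the distinct parts of $a_\rho$. The conductor term in \eqref{e-label} depends only on $\phi$ and on the isomorphism class of $\phi_j$. So $\varepsilon$ prescribes the parity of $\nu_j^-$ for each $b_i$. Put $b_0=c_0=0$, and choose $c_i\in\{c_{i-1},c_{i-1}+1\}$ with the prescribed parity. Both $c_i$ and $b_i-c_i$ are weakly increasing in $i$. Splitting each part $b_i$ as $(b_i-c_i)+c_i$ gives the required partitions $\nu_\rho^+$ and $\nu_\rho^-$.
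\end{proof}

\subsection{Supercuspidal representations}

\begin{proof}[Proof of Theorem \ref{t-main}(iii)]
Let $\nu$ be cuspidal, and suppose that $\lambda_\nu$ occurs in a member of $\Pi_\phi$. We show that $\phi=\phi_\nu$.

By part (i), $\phi=\bigoplus_\rho\phi_\rho$, where $\phi_\rho$ involves only the class of $\rho$ and has dimension $n_\rho=\dim V_\rho$. By \eqref{e-nonzero} and Corollary \ref{c-sign}(ii), $[\tl_{\nu_\rho}:\tp_{\phi_\rho}]_\sigma\ne0$. Now $\mu^{n-n_\rho}\phi_\rho$ is a parameter for $\U(V_\rho)$. Theorem \ref{t-mult}, with $s=(-1)^{n-n_\rho}$, shows that $\lambda_{\nu_\rho}$ occurs in its packet. By Proposition \ref{p-int}, $\lambda_{\nu_\rho}$ occurs in only one irreducible representation. By part (i) for $\U(V_\rho)$, the parameter $\mu^{n-n_\rho}\phi_\rho$ therefore has good parity and partition $\nu_\rho^++\nu_\rho^-$. So $\phi=\phi_\nu$.

Thus $\pi(\phi_\nu,\varepsilon_\nu)$ is the only irreducible tempered representation that contains $\lambda_\nu$, and it contains it once. The Hecke algebra of $\lambda_\nu$ acts faithfully on the tempered dual by the Plancherel theorem, so it has dimension one. By Mautner's criterion, $\cInd\,\lambda_\nu$ is irreducible and supercuspidal. It is therefore $\pi(\phi_\nu,\varepsilon_\nu)$.

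It remains to count. We use M{\oe}glin's classification \cite{Moe07,Moe14} in the following form. The packet $\Pi_\phi$ contains a supercuspidal representation only if $\phi$ is discrete and each $a_\rho$ has no gaps. This means that $a-2$ is a part whenever $a>2$ is a part. In that case it contains $2^r$ supercuspidal representations, where $r$ is the number of $\rho$ such that $a_\rho$ has an odd part.

The sum of the staircases of lengths $l$ and $m$ has distinct parts. They are the positive terms of the two sequences
\[
l+m,\ l+m-2,\ \dots\qquad\text{and}\qquad |l-m|-1,\ |l-m|-3,\ \dots
\]
Every partition with distinct parts and no gaps arises in this way from a unique unordered pair $\{l,m\}$. It has an odd part exactly when $l\ne m$. So exactly $2^r$ cuspidal data satisfy $\phi_\nu=\phi$. Exchanging $\nu_\rho^+$ and $\nu_\rho^-$ multiplies $\varepsilon_\nu(\phi_j)$ by $(-1)^{a_j}$ for the indices $j$ that belong to $\rho$, and changes no other value. The $2^r$ data thus give distinct supercuspidal members of $\Pi_\phi$, and hence all of them.
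\end{proof}

\subsection{Depth}

Oi \cite{Oi18} proved the following for quasi-split unitary groups when $p$ is large. For unramified $F/\Fo$ it now holds for every $p$.

\begin{cor}
If $\phi$ has good parity, then every $\pi\in\Pi_\phi$ has the same depth as $\tp_\phi$.
\end{cor}

\begin{proof}
By unramified descent, the points of the building of $\U(V)$ are the self-dual lattice functions $\Lambda$. The Moy--Prasad group $\U(V)_{\Lambda,r+}$ is the group of $\sigma$-fixed points of $\GL(V)_{\Lambda,r+}$, and the latter is $1+I$ for a $*$-stable ideal $I$ of $\fa(\Lambda)$. Descent commutes with inflation. So $\lambda$ is trivial on the first group if and only if $\tl$ is trivial on the second. Theorem \ref{t-mult} for $s=1$ now shows that the depth of $\tp_\phi$ is at most that of $\pi$.

Conversely, let $r$ be the depth of $\tp_\phi$, and write $\pi=\pi(\phi_\nu,\varepsilon_\nu)$. Then $\tl_0$ is trivial on the intersection of $M_0$ with $\tG_{\Lambda_x,r+}$. Let $y$ be a perturbation of $x$ for a parabolic subgroup with Levi factor $M_0$. The group $\tG_{\Lambda_x,r+}$ lies in $\tK_y$, is normal in $\tK$, and has an Iwahori decomposition. So it fixes the function $f$ in the proof of Lemma \ref{l-par}(iii). It therefore acts trivially on the irreducible representation $\Xi_y$, hence on $\Xi_x$ and on $\tl_\nu$. As $\pi$ contains $\lambda_\nu$, its depth is at most $r$.
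\end{proof}

\end{document}
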